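\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\def\tr{{\rm Tr}\,}
\def\proof{\noindent{\bf Proof: }}
\def\qed{~~{\bf QED}\medskip}
\def\bP{{\bf P}}
\def\bE{{\bf E}}
\def\cH{{\cal H}}
\def\cF{{\cal F}}
\def\cT{{\cal T}}
\def\cC{{\cal C}}
\def\cK{{\cal K}}
\def\cL{{\cal L}}
\def\cV{{\cal V}}
\def\cN{{\cal N}}
\def\ot{\otimes}
\def\eps{\varepsilon}
\def\poly{{\rm poly}}

\title{Classification of Additive Relative Entropies\\
on Non-Commutative Probability Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all functions of two or more invertible density matrices
which decrease under completely positive, trace-preserving maps and are
additive under tensor products. The Wiener--Masani factorization of a
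matrix function on the circle gives an explicit family of such
functions, each the logarithm of a Schatten norm. We show that every
other one is a mixture of limits of these. We also show that the family
determines the optimal rate at which copies of one tuple of states can
be converted exactly into copies of another, with no commutativity
assumption on either tuple. Criteria for conversion in large samples
and with a catalyst follow. For commuting states the family reduces to
the R\'enyi divergences, and the results to the theorems of Mu, Pomatto,
Strack and Tamuz and their multivariate extension.
\end{abstract}

\tableofcontents

\section{Introduction}

A relative entropy measures how well two states can be told apart. It
should not increase when both states are sent through the same
stochastic map, and it should add over independent systems. For
commutative systems, where states are probability vectors, the R\'enyi
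divergences
\[
 D_\alpha(p,q)=\frac1{\alpha-1}\log\sum_k p_k^\alpha q_k^{1-\alpha}
\]
have both properties. The work of Jensen \cite{Je} and of Mu, Pomatto,
Strack and Tamuz \cite{MPST} shows that there is essentially nothing else.

\begin{theorem}\label{thm:classical}
Let $p\ne q$ and $p'\ne q'$ be strictly positive probability vectors.
The supremum of the ratios $m/n$ for which one stochastic matrix sends
$p^{\ot n}$ to $p'^{\ot m}$ and $q^{\ot n}$ to $q'^{\ot m}$ is
\[
 \inf_{1/2\le\alpha\le\infty}\ \min\left\{
 \frac{D_\alpha(p,q)}{D_\alpha(p',q')},\
 \frac{D_\alpha(q,p)}{D_\alpha(q',p')}\right\}.
\]
Moreover, every monotone additive divergence is a mixture of the
functions $D_\alpha(p,q)$ and $D_\alpha(q,p)$.
\end{theorem}
The extension to more than two vectors is due to Farooq, Fritz,
Haapasalo and Tomamichel \cite{FFHT}.

For quantum systems the infinitesimal problem was solved by Petz
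\cite{Pz}, who found all monotone Riemannian metrics. Lesniewski and
Ruskai \cite{LR} showed that these metrics correspond one-to-one to the
symmetric relative $g$-entropies built from the relative modular
operator. They also observed that the correspondence does not extend to
all monotone relative entropies, and asked for a further condition
which would single out the $g$-entropies. We take up the underlying
classification problem with additivity as the further condition. The
resulting class differs from theirs. It contains the logarithmic
relative entropy and, after taking a logarithm, the $g$-entropies of
the power functions. It is the class that governs conversions between
many copies.

Many members of this class are known, among them the $\alpha$-$z$
divergences \cite{AD,Zh}, the geometric divergences \cite{Ma}, and the
interpolating families of \cite{MBV}. The smallest and the largest
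member of each order are known as well (see \cite{Ru}). Fritz's theory of
preordered semirings \cite{Fr} shows that exact conversion in large
samples is controlled by an abstract spectrum of monotone functionals,
and Haapasalo \cite{Ha} represents additive divergences as integrals
over such a spectrum. These results do not say what the spectrum is. To
our knowledge, it has been identified in non-commutative situations
only for restricted classes, such as classical-quantum pairs with pure
components \cite{Ve}, and for a weaker order in which the states need
only be dominated \cite{PVW}. If an error is allowed in one of the two
states, the rate is the ratio of logarithmic relative entropies
\cite{BST,WW}. Finer results are available when the target states
commute \cite{LCRTK}.

In this paper we prove the non-commutative analogue of both parts of
Theorem \ref{thm:classical}, for any number of invertible density
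matrices of any size. The R\'enyi divergences are replaced by a family
indexed by colourings of the unit circle. The circle is forced on us by
the proof. An obstruction to conversion turns out to be a point of a
polynomial hull, such a point is the centre of an analytic disc, and
the boundary of the disc supplies the colourings.

The paper is organized as follows. In Section 2 we define the family,
state the results, give examples and prove monotonicity. In Section 3
we show that the inequalities of the family allow conversion by a
difference of two completely positive maps of subexponential size. In
Section 4 we replace this difference by a stochastic map and deduce the
classification. We use neither Theorem \ref{thm:classical} nor the
theory of semirings.

\section{Relative Entropy and Matrix Factorization}

\subsection{Definitions}

Fix $r\ge2$. An {\em experiment} is a tuple $\bP=(P_1,\dots,P_r)$ of
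invertible density matrices on a finite-dimensional space $\cH$. It is
{\em separated} if the $P_i$ are distinct. We always put $P_0=I$, and
take tensor products of experiments entrywise. A {\em stochastic map}
is a completely positive, trace-preserving map. We write
$\bP\succeq\bP'$ if some stochastic map sends $P_i$ to $P'_i$ for
$1\le i\le r$.

\begin{definition}
An {\em additive relative entropy} is a real function $H$ on
experiments such that
\begin{itemize}
\item[a)] $H(\bP)\ge H(\bP')$ whenever $\bP\succeq\bP'$,
\item[b)] $H(\bP\ot\bP')=H(\bP)+H(\bP')$.
\end{itemize}
\end{definition}
No continuity or normalization is assumed. Comparison with the
one-dimensional experiment shows that $H\ge0$.

By a {\em step function} we mean a function on the unit circle which
is constant on each of finitely many arcs. Arc length is normalized to
have total mass one. Let $W$ be a step function whose values are
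positive definite matrices. By the Wiener--Masani theorem \cite{WM},
there is an analytic matrix function $F_W$ on the unit disc, bounded
and with bounded inverse, such that
\begin{equation}\label{eq:WM}
 F_W(\zeta)F_W(\zeta)^*=W(\zeta)\qquad\hbox{for almost all }|\zeta|=1 .
\end{equation}
It is unique up to a constant unitary factor on the right. Hence
$G(W)=F_W(0)F_W(0)^*$ is well defined, and
$G(W\ot W')=G(W)\ot G(W')$. This matrix is the mean of $W$ which
appears in the interpolation theory of families of Hilbert spaces
\cite{CCRSW}.

\begin{definition}\label{def:family}
A {\em colouring} is a step function $a$ with values in
$\{0,1,\dots,r\}$. Let $\theta_a$ be the length of the set
$\{a\ne0\}$. Given $\bP$, write $F_a$ and $G_a$ for $F_W$ and $G(W)$,
where $W(\zeta)=P_{a(\zeta)}$. For two colourings $a,b$, put
$\theta=(\theta_a+\theta_b)/2$ and
\begin{eqnarray*}
 H^0_{ab}(\bP)&=&-\log\big\|G_b^{1/2}G_a^{1/2}\big\|_{1/\theta},\\
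 H^i_{ab}(\bP)&=&\log\big\|G_a^{-1/2}P_i\,G_b^{-1/2}\big\|_{1/(1-\theta)},
 \qquad 1\le i\le r .
\end{eqnarray*}
We denote the set of all these functions by $\cF$.
\end{definition}
Here $\|\cdot\|_p$ is the Schatten norm, $1/0=\infty$, and
$\|\cdot\|=\|\cdot\|_\infty$. With $a,b$ understood, we also use the norms
\begin{equation}\label{eq:norms}
 |Z|_{\bP}=\|F_a(0)^{-1}ZF_b(0)^{*-1}\|_{1/(1-\theta)},\qquad
 |Y|^*_{\bP}=\|F_b(0)^*YF_a(0)\|_{1/\theta}.
\end{equation}
They are dual to each other under the pairing $\tr YZ$, and
\[
 H^0_{ab}(\bP)=-\log|I|^*_{\bP},\qquad H^i_{ab}(\bP)=\log|P_i|_{\bP}.
\]

\subsection{The classification}

\begin{theorem}\label{thm:mono}
Every $H\in\cF$ is an additive relative entropy.
\end{theorem}

Our main result says that these are all the constraints.

\begin{theorem}\label{thm:main}
Let $\bP$ be a separated experiment and $\bP'$ any experiment. The
following are equivalent.
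\begin{itemize}
\item[a)] $H(\bP)\ge H(\bP')$ for all $H\in\cF$.
\item[b)] For every $\eta>0$ there are $m\ge1$ and $n\le(1+\eta)m$ with
$\bP^{\ot n}\succeq\bP'^{\ot m}$.
\item[c)] $H(\bP)\ge H(\bP')$ for every additive relative entropy $H$.
\end{itemize}
\end{theorem}

\begin{cor}\label{cor:rate}
For separated $\bP$, the optimal rate of exact conversion is
\[
 \sup\Big\{\frac mn:\ \bP^{\ot n}\succeq\bP'^{\ot m}\Big\}
 =\inf\Big\{\frac{H(\bP)}{H(\bP')}:\ H\in\cF,\ H(\bP')>0\Big\}.
\]
If this number exceeds one, then $\bP^{\ot n}\succeq\bP'^{\ot n}$ for
all large $n$, and $\bP\ot{\bf C}\succeq\bP'\ot{\bf C}$ for some
experiment ${\bf C}$. If it is less than one, neither relation holds for
any $n\ge1$ or any ${\bf C}$.
\end{cor}

Fix a separated experiment $\bE$. We will see that $H(\bE)>0$ for every
non-zero $H\in\cF$. Let $\Sigma$ be the closure of the set of
normalized functions $H/H(\bE)$ in the topology of pointwise convergence.

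\begin{theorem}\label{thm:class}
The space $\Sigma$ is compact. A function $H$ is an additive relative
entropy if and only if there is a finite positive Radon measure $\mu$
on $\Sigma$ such that
\[
 H(\bP)=\int_\Sigma H'(\bP)\,d\mu(H')\qquad\hbox{for all }\bP .
\]
\end{theorem}

The implications (b) $\Rightarrow$ (c) $\Rightarrow$ (a) in Theorem
\ref{thm:main} are immediate from Theorem \ref{thm:mono}. Sections 3
and 4 are mainly devoted to (a) $\Rightarrow$ (b).

\subsection{Examples}

Take $r=2$ and $\bP=(P,Q)$. Suppose $W$ equals $B$ on a set of length
$t$ and $A$ elsewhere. Let $h$ be the analytic function whose real part
is the harmonic extension of the indicator of that set, with $h(0)=t$.
Then $F_W=A^{1/2}(A^{-1/2}BA^{-1/2})^{h/2}$, so $G(W)$ is the weighted
geometric mean $A\#_tB$.

\medskip\noindent{\bf Example 1:} Choose $a$ with colours $0,2$ and $b$
with colours $0,1$, so that $G_a=Q^t$ and $G_b=P^s$ with
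$s,t\in[0,1]$. Then $H^0_{ab}$ and $H^1_{ab}$ are multiples of
\[
 \log\tr\big(Q^{\frac{1-\alpha}{2z}}P^{\frac\alpha z}
 Q^{\frac{1-\alpha}{2z}}\big)^z .
\]
The first gives $0<\alpha<1$ with $z\ge\max(\alpha,1-\alpha)$. The
second gives $\alpha>1$ with $\max(\alpha/2,\alpha-1)\le z\le\alpha$.
These are exactly the regions of monotonicity found by Zhang \cite{Zh}.
For $z=1$ we obtain $\tr P^\alpha Q^{1-\alpha}$, and
$\tr P(\log P-\log Q)$ is a limit of multiples of these divergences.

\medskip\noindent{\bf Example 2:} Let $a$ have colours $1,2$, so that
$G_a=P\#_tQ$. If $b=a$, then $H^0_{ab}=-\log\tr P\#_tQ$. If $b\equiv0$,
then $H^1_{ab}=\frac12\log\tr P(P\#_tQ)^{-1}P$. These are the geometric
divergences of orders $1-t$ and $1+t$.

\medskip\noindent{\bf Example 3:} If $a\equiv2$ and $b\equiv1$, then
$H^1_{ab}=\frac12\log\|Q^{-1/2}PQ^{-1/2}\|$.

\medskip
If the states commute, $G_a$ is a product of their powers, and $\cF$
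consists of multiples of classical R\'enyi divergences. In general, a
colouring with three or more colours leads to a Riemann--Hilbert
problem with piecewise constant data.

\subsection{Monotonicity proof}

The proof uses complex interpolation in the manner of \cite{Be,Pi}. We
begin with a standard fact.

\begin{lemma}\label{lem:interp}
Let $E$ be a finite union of arcs, of length $t$. A matrix $u$ satisfies
$\|u\|_{2/t}\le1$ if and only if it is the value at $0$ of a bounded
analytic function with $\|u(\zeta)\|_2\le1$ almost everywhere on $E$ and
$\|u(\zeta)\|\le1$ almost everywhere off $E$.
\end{lemma}
\proof If $u=U|u|$ and $t>0$, take $U|u|^{h(z)/t}$, with $h$ as above
and the power equal to zero on the kernel. If $t=0$, take the constant
function. For the converse, let $\|v\|_{2/(1-t)}\le1$ and extend $v$ in
this way using the complement of $E$. Then $\|uv\|_2\le1$ on the
circle, hence at $0$. Now take the supremum over $v$. \qed

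\noindent{\bf Proof of Theorem \ref{thm:mono}:} Additivity follows from
the multiplicativity of $G$ and of the Schatten norms. Let
$\phi(Z)=\sum_kV_kZV_k^*$ be a stochastic map sending $\bP$ to $\bP'$.
A prime on $F_a$ will refer to $\bP'$. Suppose
\begin{equation}\label{eq:uv}
 \|u_a\|_{2/(1-\theta_a)}\le1,\qquad\|v_a\|_{2/\theta_a}\le1 .
\end{equation}
Extend $u_a$ and $v_a$ by Lemma \ref{lem:interp}, using the sets
$\{a=0\}$ and $\{a\ne0\}$ respectively. The function
\[
 \sum_k\|v_aF_a'^{-1}V_kF_au_a\|_2^2
\]
is bounded and subharmonic. On $\{a=0\}$ the matrices $F_a,F_a'$ are
unitary and $\sum_kV_k^*V_k=I$, so the function is at most
$\|u_a\|_2^2\le1$. On $\{a=i\}$ it is at most
$\tr v_aF_a'^{-1}\phi(P_i)F_a'^{*-1}v_a^*=\|v_a\|_2^2\le1$. Hence it is
at most one at the origin.

If $|Z|_\bP\le1$ and $|Y|^*_{\bP'}\le1$, polar decomposition gives
\[
 Z=F_a(0)u_au_b^*F_b(0)^*,\qquad Y=F_b'(0)^{*-1}v_b^*v_aF_a'(0)^{-1},
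\]
with (\ref{eq:uv}) valid for both $a$ and $b$. The Schwarz inequality
then yields $|\tr Y\phi(Z)|\le1$. By duality,
$|P_i'|_{\bP'}\le|P_i|_\bP$ and $|I|^*_\bP\le|I|^*_{\bP'}$. \qed

\section{Conversion by Signed Maps}

From now on $\bP$ is a separated experiment on $\cH$, and $\bP'$ is an
experiment on $\cH'$. We write $\poly(n)$ for a polynomial bound
depending only on the dimensions.

We use Schur--Weyl duality in the following form. The $n$th tensor
power of a fixed space is $\bigoplus_\lambda\cV_\lambda\ot{\bf C}^{d_\lambda}$,
where the $\cV_\lambda$ are inequivalent irreducible representations of
the unitary group and $\sum_\lambda\dim\cV_\lambda\le\poly(n)$. The
permutation-invariant operators are those of the form
$\bigoplus_\lambda S_\lambda\ot I$. They are spanned by the tensor
powers of density matrices. Finally, the projection onto the symmetric
subspace equals its rank times the average of
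$(|v\rangle\langle v|)^{\ot n}$ over unit vectors $v$.

\subsection{Profiles}

An {\em $(n,m)$-map} is a completely positive map $\phi$ from operators
on $\cH^{\ot n}$ to operators on $\cH'^{\ot m}$. It need not preserve
the trace. With $\widehat\phi$ its adjoint, put
\[
 S_0(\phi)=\widehat\phi(I),\qquad
 S_i(\phi)=(P_i'^{\ot m})^{-1/2}\phi(P_i^{\ot n})(P_i'^{\ot m})^{-1/2}
 \quad(1\le i\le r).
\]
Let $\nu_i(\phi)=\|S_i(\phi)\|$ and $\nu=\max_i\nu_i$. We are looking
for a map with $S_i(\phi)=I$ for $0\le i\le r$.

We test these equations on product states. For a density matrix
$\omega$ on the appropriate space, define positive semi-definite
operators on $\cH\ot\cH'$ by
\[
 \Theta_0(\omega)=\omega^T\ot I,\qquad
 \Theta_i(\omega)=P_i^T\ot P_i'^{-1/2}\omega P_i'^{-1/2}.
\]
Let $\cT_i$ be the range of $\Theta_i$, and let
$\cT=\cT_0\cup\dots\cup\cT_r$. For $i\ge1$, the sets $\cT_0$ and $\cT_i$
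meet in the single point $\Theta_0(P_i)=\Theta_i(P_i')$. There are no
other intersections, because $\bP$ is separated. Every point of $\cT$
is uniquely of the form $A^T\ot B$ with $\tr A=1$. The {\em profile} of
$\phi$ is the continuous function
\[
 f_\phi(A^T\ot B)=\tr B^{\ot m}\phi(A^{\ot n})
\]
on $\cT$. Its value at $\Theta_i(\omega)$ is the expectation of
$S_i(\phi)$ in a tensor power of $\omega$. In particular
$0\le f_\phi\le\nu_i(\phi)$ on $\cT_i$. Both $f_\phi$ and $\nu_i(\phi)$
are multiplicative under tensor products of maps.

Call $\phi$ {\em symmetric} if all $S_i(\phi)$ are permutation
invariant. Averaging over permutations of the inputs and outputs makes
any map symmetric. It does not change the profile or increase any $\nu_i$.

\begin{lemma}\label{lem:post}
If $\phi$ is symmetric, then
$\nu_i(\phi)\le\poly(n+m)\max_{\cT_i}f_\phi$. If also $f_\phi=1$, then
$\phi$ is a stochastic map sending $\bP^{\ot n}$ to $\bP'^{\ot m}$.
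\end{lemma}
\proof The first claim is the post-selection inequality \cite{CKR}.
The normalized projection onto the top eigenspace of $S_i(\phi)$ has a
purification in the symmetric subspace. Bound this pure state by the
projection onto that subspace, and use the integral formula above. The
second claim holds because tensor powers span the invariant operators.
\qed

Let $\cC[m,e]$ be the set of profiles of $(n,m)$-maps with $n\le m+e$.
Discarding an additional input does not change a profile, so
$\cC[m,e]$ is a convex cone. Furthermore
\[
 \cC[m,e]\cdot\cC[m',e']\subset\cC[m+m',e+e'].
\]
By Lemma \ref{lem:post}, statement (b) of Theorem \ref{thm:main} says
that for every $\eta>0$ we have $1\in\cC[m,\eta m]$ for some $m\ge1$.

\begin{lemma}\label{lem:spare}
There is an integer $\kappa$ with the following property. If $\phi$ is
an $(n,m)$-map with $m\ge1$, $n\le m+e$ and $\nu(\phi)\le1-\exp(-m)$, then
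$1-f_\phi\in\cC[m,e+\kappa m]$. In particular $1\in\cC[m,\kappa m]$.
\end{lemma}
\proof Put $S=I-S_0(\phi)$ and
$R_i=P_i'^{\ot m}-\phi(P_i^{\ot n})$. Then $S>0$ and
$\tr R_i=\tr SP_i^{\ot n}$. The states $\rho_i=R_i/\tr R_i$ are at least
$c^mI$, where $c>0$ depends only on $\bP'$.

Since the $P_i$ are distinct, a measurement on $\kappa m$ copies
identifies $i$ with error exponentially small in $\kappa m$. Let
$M_{ij}$ be the probability of the answer $j$ when the state is $P_i$.
The matrices $\sigma_j=\sum_i(M^{-1})_{ji}\rho_i$ have trace one. If
$\kappa$ is large enough, independently of $m$ and $\phi$, they are
within $c^m$ of $\rho_j$ and so are states. Measuring and then
preparing $\sigma_j$ is a stochastic map $\psi$ with
$\psi(P_i^{\ot\kappa m})=\rho_i$. The map
$Z\ot Z'\mapsto\tr(SZ)\,\psi(Z')$ has profile $1-f_\phi$. \qed

\begin{lemma}\label{lem:unity}
For every finite open cover $\{U_j\}$ of $\cT$ there are $c,C>0$ such
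that, for each $k\ge1$, one can find $t_j\in\cC[k,\kappa k]$ with
$\sum_jt_j=1$ and $t_j\le Ce^{-ck}$ outside $U_j$.
\end{lemma}
\proof Choose finitely many $(1,1)$-maps whose Choi matrices span all
Hermitian matrices, scaled so that their sum has $\nu\le1/2$. Their
profiles separate the points of $\cT$. Adding the complementary profile
from Lemma \ref{lem:spare}, we obtain $f_l\in\cC[1,\kappa]$ with
$\sum_lf_l=1$. The map $f=(f_l)$ identifies $\cT$ with a compact set of
probability vectors. Choose $\delta>0$ so that every ball of radius
$2\delta$ in this set lies in some $U_j$.

Expand $(\sum_lf_l)^k$. Each term has a vector of frequencies. Take the
nearest point of $f(\cT)$, and assign the term to an index $j$ for which
$U_j$ contains the $2\delta$-ball about that point. Let $t_j$ be the sum
of the terms assigned to $j$. If $\Theta\notin U_j$, all these terms have
frequencies at distance at least $\delta$ from $f(\Theta)$. Hoeffding's
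inequality gives the bound. \qed

\subsection{A polynomial hull}

Until the end of Section \ref{sect:pos} we assume statement (a) of
Theorem \ref{thm:main}. Sufficiently high tensor powers of distinct
states are linearly independent, and it suffices to prove (b) for a
common tensor power of $\bP$ and $\bP'$. We may therefore assume that
there is a linear trace-preserving map $\Lambda$ with
$\Lambda(P_i)=P_i'$. Define a linear functional on operators on
$\cH\ot\cH'$ by
\[
 \ell(Z^T\ot Y)=\tr Y\Lambda(Z).
\]
Then $\ell=1$ on $\cT$. Let $\cL$ be the union of the complex spans of
the $\cT_i$. It consists of the operators $Z^T\ot I$ and $P_i^T\ot Y$. Put
\[
 \cK=\{\Theta'^{1/2}C\,\Theta^{1/2}:\ \Theta,\Theta'\in\cT,\ \|C\|\le1\}.
\]
This set is compact and has non-empty interior. It is invariant under
adjoints and under multiplication by scalars of modulus one. Its
polynomial hull $\widehat\cK$ is the set of $T$ with
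$|p(T)|\le\max_\cK|p|$ for all holomorphic polynomials $p$.

We use Poletsky's theorem \cite{Po} (see also \cite{BS}). {\em Let $K$ be a
compact subset of an open ball $B\subset{\bf C}^N$, let $x\in\widehat K$,
let $U\supset K$ be open, and let $\eps>0$. Then there is a continuous
map of the closed unit disc into $B$, analytic in the interior, which
sends $0$ to $x$ and sends the circle into $U$, apart from a set of
length less than $\eps$.}

\begin{lemma}\label{lem:hull}
If $T\in\cL\cap\widehat\cK$, then $|\ell(T)|\le1$.
\end{lemma}
\proof Fix $\eps>0$. The open sets
\[
 \{X:\ \|\Theta'^{-1/2}X\Theta^{-1/2}\|<1+\eps\},\qquad
 \Theta,\Theta'\in\cT\hbox{ invertible},
\]
cover $\cK$. To see this, mix a point of $\cT_i$ with a small multiple
of an invertible point of $\cT_i$. Apply Poletsky's theorem to the union
of these sets, and let $T(z)$ be the resulting disc. Since $T(\zeta)$ is
continuous, there are step functions $\Theta(\zeta),\Theta'(\zeta)$, with
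invertible values in $\cT$, such that
\begin{equation}\label{eq:bdry}
 \|\Theta'(\zeta)^{-1/2}T(\zeta)\Theta(\zeta)^{-1/2}\|\le1+\eps
\end{equation}
outside a set of length $\eps$. On the exceptional set we give
$\Theta,\Theta'$ one fixed value. The left side of (\ref{eq:bdry}) is
then bounded there by a constant $M\ge1$ independent of $\eps$.

Write $\Theta(\zeta)=A(\zeta)^T\ot B(\zeta)$ with $\tr A=1$, and choose
a colouring $a$ with $\Theta(\zeta)\in\cT_{a(\zeta)}$. The analytic function
\[
 \Gamma_a=F_A^{\,T}\ot(F_{B^{-1}})^{-1}
\]
satisfies $\Gamma_a^*\Gamma_a=\Theta$ on the circle. The function
$F_a^{-1}F_A$ has Hilbert--Schmidt norm one on $\{a=0\}$ and is unitary
elsewhere. The function $(F_{B^{-1}})^{-1}F_a'$ is unitary on
$\{a=0\}$, and on $\{a=i\}$ its squared Hilbert--Schmidt norm is
$\tr BP_i'=1$. Lemma \ref{lem:interp} therefore gives
\[
 \Gamma_a(0)=(F_a(0)u_a)^T\ot v_aF_a'(0)^{-1},
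\]
with $u_a,v_a$ invertible and satisfying (\ref{eq:uv}). Define $b$ and
$\Gamma_b$ in the same way from the reflected function
$\Theta'(\bar\zeta)$.

The function $C(z)=\Gamma_b(\bar z)^{*-1}T(z)\Gamma_a(z)^{-1}$ is bounded
and analytic. Its norm on the circle is the left side of
(\ref{eq:bdry}). Since $\log\|C\|$ is subharmonic,
$\|C(0)\|\le(1+\eps)M^\eps$. Now $T=Z^T\ot Y$ is a product. Hence
$C(0)=C_1^T\ot C_2$, where
\[
 Z=F_a(0)u_aC_1u_b^*F_b(0)^*,\qquad
 Y=F_b'(0)^{*-1}v_b^*C_2v_aF_a'(0)^{-1}.
\]
H\"older's inequality shows that
\begin{equation}\label{eq:key}
 |Z|_\bP\,|Y|^*_{\bP'}\le\|C_1\|\,\|C_2\|\le(1+\eps)M^\eps .
\end{equation}
If $Y=I$, the hypothesis on $H^0_{ab}$ gives
\[
 |\ell(T)|=|\tr Z|\le|Z|_\bP|I|^*_\bP\le|Z|_\bP|I|^*_{\bP'} .
\]
If $Z=P_i$, the hypothesis on $H^i_{ab}$ gives
\[
 |\ell(T)|=|\tr YP_i'|\le|P_i'|_{\bP'}|Y|^*_{\bP'}\le|P_i|_\bP|Y|^*_{\bP'}.
\]
In either case apply (\ref{eq:key}) and let $\eps\to0$. \qed

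\subsection{Maps of subexponential size}

The next proof uses the spectral radius formula to extend a polynomial
with subexponential loss. This idea is known from the study of
submultiplicative norms on section rings; see \cite{Fi}.

\begin{theorem}\label{thm:signed}
For each $n$ there are $s_+,s_-\in\cC[n,0]$ with
\[
 s_+-s_-=1,\qquad\max_\cT s_\pm\le e^{o(n)} .
\]
They are profiles of $(n,n)$-maps with permutation-invariant Choi matrices.
\end{theorem}
\proof Give the homogeneous polynomials of degree $n$ the supremum norm
on $\cK$, and divide by those which vanish on $\cL$. The $\ell^1$-sum of
these quotients over $n\ge0$ is a commutative Banach algebra. A
character is evaluation at a point $T$. This point lies in $\cL$, and
$|p(T)|\le\max_\cK|p|$ for homogeneous $p$. The homogeneous parts of any
polynomial are bounded on $\cK$ by its maximum, so in general
$|p(T)|\le(1+\deg p)\max_\cK|p|$. Applying this to powers of $p$ shows
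that $T\in\widehat\cK$.

By Lemma \ref{lem:hull}, the class of $\ell$ has spectral radius at
most one. There is thus a homogeneous polynomial of degree $n$ which
equals $\ell^n$ on $\cL$ and is at most $e^{o(n)}$ on $\cK$. Write it as
$\tr JT^{\ot n}$ with $J$ permutation invariant. After passing to the
Hermitian part we have $J=J^*$ and
\begin{equation}\label{eq:J}
 \tr J\Theta^{\ot n}=1\quad(\Theta\in\cT),\qquad
 |\tr JT^{\ot n}|\le e^{o(n)}\quad(T\in\cK).
\end{equation}

The operators $\Theta^{\ot n}$, $\Theta\in\cT$, span a real space of
dimension at most $\poly(n)$. Choose among them a basis
$\{\Theta_{(j)}^{\ot n}\}$ whose determinant has maximal modulus. By
Cramer's rule every $\Theta^{\ot n}$ has coefficients of modulus at most
one in this basis. Hence
\[
 \Theta^{\ot n}\le R:=\sum_j\Theta_{(j)}^{\ot n}\qquad(\Theta\in\cT).
\]
In particular $R$ is invertible. Put
$\Omega=R^{-1/2}|R^{1/2}JR^{1/2}|R^{-1/2}$. Then $\Omega\ge\pm J$, and
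\begin{equation}\label{eq:Omega}
 \tr\Omega\,\Theta^{\ot n}\le\|R^{1/2}JR^{1/2}\|_1
 \le\sum_{j,k}\big\|(\Theta_{(j)}^{1/2})^{\ot n}J
 (\Theta_{(k)}^{1/2})^{\ot n}\big\|_1 .
\end{equation}
For an invariant operator $X=\bigoplus X_\lambda\ot I$, Schur
orthogonality gives
\[
 \int|\tr XU^{\ot n}|^2dU=\sum_\lambda
 \frac{d_\lambda^2\|X_\lambda\|_2^2}{\dim\cV_\lambda},
\]
and so $\|X\|_1\le\poly(n)\max_U|\tr XU^{\ot n}|$, with $U$ unitary. By
(\ref{eq:J}), the right side of (\ref{eq:Omega}) is therefore
$e^{o(n)}$.

The profile of an $(n,n)$-map with Choi matrix $X$ is
$\tr X\Theta^{\ot n}$. The maps with Choi matrices $(\Omega\pm J)/2$
have the required properties. \qed

\section{Conversion by Stochastic Maps}

Theorem \ref{thm:signed} gives a completely positive map whose profile
lies between $1$ and $e^{o(n)}$. We first improve it so that it is
nearly exact at one prescribed point of $\cT$. We then patch these local
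solutions together, and use $s_\pm$ once more to remove the remaining error.

\subsection{Approximation by polynomials of low degree}

The following approximation is standard; see \cite{SV}.

\begin{lemma}\label{lem:exp}
For $L\ge1$ and $0<\delta<1$ there are real polynomials $p_n$ such that
\[
 |p_n(x)-e^{-nx}|\le2e^{-\delta^2n/(2L)}\quad(0\le x\le L),\qquad
 \|p_n(M)\|\le(3+4\|M\|)^{\delta n}
\]
for every operator $M$ on a normed space.
\end{lemma}
\proof Let $X$ be the position at time $nL/2$ of a continuous-time
simple random walk. Its characteristic function is
$\exp[-nL(1-\cos\vartheta)/2]$. Hence
$e^{-nx}=\sum_j{\rm Prob}(|X|=j)\,T_j(1-2x/L)$, where $T_j$ are the
Chebyshev polynomials. Keep the terms with $j\le\delta n$. The first
estimate is Chernoff's bound with parameter $\delta/L$. The second
follows from the recurrence for $T_j$. \qed

\begin{lemma}\label{lem:local}
Let $\omega$ be an invertible density matrix,
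$L=\max(1,\|\log\omega\|)$ and $0<\delta<1$. There are Hermitian
operators $T$ on the $n$th tensor power, commuting with
$\omega^{\ot n}$, with these properties as $n\to\infty$.
\begin{itemize}
\item[a)] $\|T\|\le1+o(1)$ and $\tr\omega^{\ot n}(I-T)^2\to0$.
\item[b)] For each fixed invertible $g$,
$\|g^{\ot n}T(g^{-1})^{\ot n}\|\le C_g^{\delta n}e^{o(n)}$, with $C_g$
independent of $\delta$.
\item[c)] If $B^*B$ is permutation invariant, then
\[
 \|BT\|\le e^{o(n)}\left[(\tr\omega^{\ot n}B^*B)^{1/2}
 +e^{-\delta^2n/(2L)}\|B\|\right].
\]
\end{itemize}
\end{lemma}
\proof Let $D$ act as the scalar $d_\lambda$ on the $\lambda$th
Schur--Weyl summand. Put $W=D\omega^{\ot n}=\bigoplus W_\lambda\ot I$.
For invariant $S$ we have
$\tr\omega^{\ot n}S=\sum_\lambda\tr W_\lambda S_\lambda$. Consequently
$\omega^{\ot n}\le W\le I$, and
\begin{equation}\label{eq:W}
 \|BW^{1/2}\|^2\le\tr\omega^{\ot n}B^*B,\qquad
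 \tr\omega^{\ot n}\,{\bf 1}_{\{W<\eps\}}\le\eps\,\poly(n).
\end{equation}
Let $M=-(2n)^{-1}\log W$. Its spectrum lies in $[0,L]$. It is the sum
of an average of one-body operators and the bounded operator
$-(2n)^{-1}\log D$, which commutes with $g^{\ot n}$. Hence
$\|g^{\ot n}M(g^{-1})^{\ot n}\|$ is bounded uniformly in $n$. Define
\[
 h(x)=\sum_{j\le\sqrt n}\frac{(nx)^j}{j!},\qquad
 T=p_n(M)h(M),\qquad T_*=W^{1/2}h(M).
\]
Applied to operators of uniformly bounded norm, $h$ has norm
$e^{o(n)}$. Lemma \ref{lem:exp} now gives (b), and also
$\|T-T_*\|\le e^{-\delta^2n/(2L)+o(n)}$. Together with (\ref{eq:W}) this
gives (c).

Finally, $e^{-nx}h(x)$ is the probability that a Poisson variable of
mean $nx$ is at most $\sqrt n$. So $0\le T_*\le I$, and
$T_*\ge1-n^{-1/4}$ on the spectral subspace where $nM\le n^{1/4}$. By
(\ref{eq:W}) this subspace has weight tending to one in the state
$\omega^{\ot n}$. This proves (a). \qed

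\subsection{Conversion at one point}

\begin{lemma}\label{lem:amp}
Let $\Theta\in\cT$ and $\eps>0$. Along an infinite sequence of $n$ there
are $(n,n)$-maps $\phi_n$ such that $f_{\phi_n}(\Theta)\to1$,
$\nu(\phi_n)\le e^{\eps n}$, and $\nu_i(\phi_n)\le1+o(1)$ for each $i$
with $\Theta\in\cT_i$.
\end{lemma}
\proof Suppose first that $\Theta$ is invertible. Let $\cV$ be the space
of operators from $\cH$ to $\cH'\ot{\cal E}$, where
$\dim{\cal E}=\dim\cH\cdot\dim\cH'$. An element $A\in\cV^{\ot n}$ is a
column of Kraus operators $A_k$, and defines an $(n,n)$-map $\phi_A$.
Let $A^{(0)}=A$, and for $i\ge1$ let $A^{(i)}$ be the column with
entries $(P_i^{\ot n})^{1/2}A_k^*(P_i'^{\ot n})^{-1/2}$. Then
$S_i(\phi_A)=A^{(i)*}A^{(i)}$. Put
\[
 N_i(A)=\|A^{(i)}\|=\nu_i(\phi_A)^{1/2},\qquad
 [A]=f_{\phi_A}(\Theta)^{1/2}.
\]
The norm $[\,\cdot\,]$ is the tensor power of a Hilbert norm on $\cV$.
If $\Theta=\Theta_i(\omega)$, then
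$[A]=\|A^{(i)}(\omega^{\ot n})^{1/2}\|_2\le N_i(A)$.

Every linear map $\tau$ of $\cV$ is a linear combination of maps which
multiply by fixed operators on $\cH$, $\cH'$ and ${\cal E}$. Hence, when
$\tau$ acts on one factor of $\cV^{\ot n}$, its norm for each $N_i$ is
at most $C\|\tau\|$, with $C$ independent of $n$.

\medskip\noindent{\em Step 1. A one-copy model.} The square root of the
Choi matrix of $s_+$ defines a symmetric tensor $A_n\in\cV^{\ot n}$. By
Theorem \ref{thm:signed} and Lemma \ref{lem:post}, $[A_n]\ge1$ and
$N_j(A_n)\le e^{o(n)}$ for all $j$. The integral formula for the
symmetric projection gives $V_n\in\cV$ with $[V_n]=1$ and
$|\langle V_n^{\ot n},A_n\rangle|\ge1/\poly(n)$. Pass to a subsequence
along which $V_n\to V$. Choose unitary maps $\tau_n\to1$ of $\cV$ with
$\tau_nV_n=V$. The norm of $\tau_n^{\ot n}$ for each $N_j$ is
$e^{o(n)}$. Applying this map and rescaling, we may assume
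\begin{equation}\label{eq:overlap}
 \langle V^{\ot n},A_n\rangle=1,\qquad N_j(A_n)\le e^{o(n)}\quad(0\le j\le r).
\end{equation}

If $\Theta=\Theta_i(\omega)$, then (\ref{eq:overlap}) implies
$1\le\|V^{(i)}\omega\|_1^nN_i(A_n)$, and so
$\|V^{(i)}\omega\|_1\ge1$. On the other hand, if $U$ is the partial
isometry in the polar decomposition of $V^{(i)}\omega$, then
\[
 \|V^{(i)}\omega\|_1=\tr U^*V^{(i)}\omega
 \le\|U\omega^{1/2}\|_2\,\|V^{(i)}\omega^{1/2}\|_2\le1 .
\]
Equality holds throughout. Since $\omega$ is invertible, $V^{(i)}=U$ is
an isometry.

\medskip\noindent{\em Step 2. Approximation in the Hilbert norm.} We
claim that for every $\eps_1>0$ there are $c>0$ and symmetric tensors
$A_n'$ such that, for large $n$,
\begin{equation}\label{eq:L2}
 [A_n'-V^{\ot n}]\le e^{-cn},\qquad
 N_j(A_n')\le e^{\eps_1n}\quad(0\le j\le r).
\end{equation}
Let $\Pi$ be the orthogonal projection of $\cV$ onto $V$, and let $\cN$
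be the sum of $1-\Pi$ over the $n$ factors. This operator is
self-adjoint, with spectrum $\{0,\dots,n\}$ and kernel spanned by
$V^{\ot n}$. Its norm for each $N_j$ is at most $Cn$. Take $p_n$ from
Lemma \ref{lem:exp} with $L=2$, let $k=\lfloor\mu n\rfloor$, and put
\[
 q(x)=p_n(2x/n)\prod_{l=1}^k(1-x/l).
\]
(Such products are familiar from low-degree approximations of the AND
function \cite{KLS}.) Then $|q(0)-1|\le2e^{-\delta^2n/4}$ and
$q(1)=\dots=q(k)=0$. For integers $k<x\le n$,
\[
 |q(x)|\le\binom{x-1}{k}\left(e^{-2x}+2e^{-\delta^2n/4}\right)
 \le e^{-k}+2\binom nke^{-\delta^2n/4}.
\]
This is exponentially small if $\mu>0$ is small in terms of $\delta$.
The norm of $q(\cN)$ for each $N_j$ is at most
\[
 (3+8C)^{\delta n}\,\frac{((C+1)n)^k}{k!}.
\]
Choosing first $\delta$ and then $\mu$ small makes this at most
$e^{\eps_1n/2}$. By (\ref{eq:overlap}), $A_n'=q(\cN)A_n$ satisfies
(\ref{eq:L2}).

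\medskip\noindent{\em Step 3. Approximation in the operator norm.} For
each $i$ with $\Theta=\Theta_i(\omega)$, take $T_i$ from Lemma
\ref{lem:local} for this $\omega$, with a new value of $\delta$. Define
$R_i$ by $(R_iA)^{(i)}=A^{(i)}T_i$. Thus $R_0$ multiplies the Kraus
operators on the right by $T_0$. For $i\ge1$, $R_i$ multiplies them on
the left by $(P_i'^{\ot n})^{1/2}T_i(P_i'^{\ot n})^{-1/2}$. By part (b)
of that lemma, we can fix $\delta$ so that $R_i$ has norm at most
$e^{\eps n/8}$ for every $N_j$ and all large $n$. Now apply Step 2 with
$\eps_1<\eps/8$ and $\eps_1<\delta^2/(2L)$, for each of the values of
$L$ involved.

Let $B=A_n'-V^{\ot n}$. Then $B$ is symmetric, $[B]\le e^{-cn}$ and
$N_i(B)\le2e^{\eps_1n}$. Part (c) gives $N_i(R_iB)\to0$. Since
$V^{(i)}$ is an isometry, part (a) gives
\[
 N_i(R_iV^{\ot n})\le1+o(1),\qquad[R_iV^{\ot n}-V^{\ot n}]\to0 .
\]
If $\Theta$ lies in only one $\cT_i$, the map defined by $R_iA_n'$ has
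the required properties.

Otherwise $\Theta=\Theta_0(P_i)=\Theta_i(P_i')$. Then $T_0$ commutes
with $P_i^{\ot n}$ and $T_i$ commutes with $P_i'^{\ot n}$. It follows
that the commuting maps $R_0$ and $R_i$ both have norm at most $1+o(1)$
for each of $N_0$, $N_i$ and $[\,\cdot\,]$. So $R_0R_iB$ tends to zero in
these three norms, and $R_0R_iA_n'$ defines the required map.

\medskip\noindent{\em Step 4. Singular points.} A singular
$\Theta=\Theta_i(\omega)$ lies in only one $\cT_i$. If $i=0$, let
$\Delta(Z)=(1-t)Z+t(\tr Z)P_1$, and precede the map constructed for
$\Theta_0(\Delta(\omega))$ by $\Delta^{\ot n}$. If $i\ge1$, let
$\Delta(Z)=(1-t)Z+t(\tr Z)P_i'$, and follow the map constructed for
$\Theta_i(\Delta(\omega))$ by $\Delta^{\ot n}$. In both cases the new
profile at $\Theta$ is the old profile at the modified point. The norm
$\nu_i$ does not increase, and the others are multiplied by at most
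$(1+Ct)^n$. Take $t$ small, and use $\eps/2$ in the invertible case. \qed

\begin{theorem}\label{thm:point}
Let $\Theta\in\cT$ and $0<\eta<1/3$. For arbitrarily large $m$ there is
an $(n,m)$-map $\phi$ with $n\le(1+\eta)m$, $\nu(\phi)\le1-\eta$ and
$f_\phi(\Theta)>1-2\eta$.
\end{theorem}
\proof Let $\cT'$ be the union of those $\cT_i$ which do not contain
$\Theta$. Apply Lemma \ref{lem:unity} to the cover by
$\cT\setminus\cT'$ and $\cT\setminus\{\Theta\}$. We obtain
$t,1-t\in\cC[k,\kappa k]$ with $t(\Theta)\to1$ and $t\le Ce^{-ck}$ on
$\cT'$. Realize both by symmetric maps with the same number of inputs,
and let $\psi$ be the map with profile $t$. By Lemma \ref{lem:post},
$\nu(\psi)\le1$, and for large $k$ we have $\nu_i(\psi)\le e^{-ck/2}$
whenever $\Theta\notin\cT_i$.

Take $\phi_n$ from Lemma \ref{lem:amp} with $\eps<c\eta/(2\kappa)$, and
let $k=\lfloor\eta n/\kappa\rfloor$. Then
$\nu(\phi_n\ot\psi)\le1+o(1)$, and the profile of $\phi_n\ot\psi$ at
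$\Theta$ tends to one. This map has $n+k$ outputs and at most
$n+k+\eta n$ inputs. Multiply it by $1-3\eta/2$. \qed

\subsection{Exact conversion}\label{sect:pos}

We now complete the proof of Theorem \ref{thm:main}. The argument is in
the spirit of the positivity theorems of P\'olya and of Catlin and
D'Angelo \cite{CD}. Fix $0<\eta<1/3$ and $N=\lceil1/\eta\rceil$. In this
section, constants implied by $O(\cdot)$ depend only on $\kappa$.

\medskip\noindent{\em Step 1. An approximate solution.} We claim that
there is $c>0$ such that, for arbitrarily large $n$, there is a function
$g$ with
\begin{equation}\label{eq:approx}
 g\in\cC[n,O(\eta n)],\qquad1-g\in\cC[n,O(n)],\qquad1-g\le e^{-cn}.
\end{equation}
By Theorem \ref{thm:point} and compactness, there are finitely many
$g_j\in\cC[m_j,\eta m_j]$ such that the open sets
$U_j=\{g_j>1-2\eta\}$ cover $\cT$. We take $m_j\ge\log(1/\eta)$, so
that $1-g_j\in\cC[m_j,(\eta+\kappa)m_j]$ by Lemma \ref{lem:spare}.

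Let $n_0$ be a large common multiple of the $m_j$. Put $l_j=n_0/m_j$ and
\[
 h_j=\sum_{k\le3\eta l_j}\binom{l_j}{k}g_j^{\,l_j-k}(1-g_j)^k .
\]
Then $h_j\in\cC[n_0,O(\eta n_0)]$. The function $1-h_j$ is the sum of
the remaining terms, so it lies in $\cC[n_0,O(n_0)]$. By Hoeffding's
inequality it is at most $e^{-2\eta^2l_j}$ on $U_j$. Take $t_j$ from
Lemma \ref{lem:unity} with $k=\lceil\eta n_0\rceil$, and let
$g=\sum_jt_jh_j$. At each point of $\cT$, every term of
$1-g=\sum_jt_j(1-h_j)$ has an exponentially small factor. This proves
(\ref{eq:approx}) with $n=n_0+k$.

\medskip\noindent{\em Step 2. An exact solution with a small negative
part.} Take $s_\pm\in\cC[n,0]$ from Theorem \ref{thm:signed}. Since
$s_+-s_-=1$,
\[
 1=g^N\cdot1+(1-g)\sum_{j=0}^{N-1}g^j(s_+-s_-)^{N-j}.
\]
Regard the factor $1$ in the first term as an element of
$\cC[n,\kappa n]$, and expand the powers. Put $m=(N+1)n$. Up to its
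sign, every term lies in $\cC[m,O(\eta m)]$, because it contains only one
factor from $\cC[n,O(n)]$ besides powers of $g$ and $s_\pm$. Collecting
terms by sign gives
\[
 1=p-q,\qquad p,q\in\cC[m,O(\eta m)] .
\]
Every negative term contains $1-g$, and $N$ is fixed. Hence
$\max_\cT q\le e^{-cn+o(n)}$.

\medskip\noindent{\em Step 3. Removal of the negative part.} Put
$\eps=e^{-cn/2}$. By Lemma \ref{lem:post}, for large $n$ the function
$q/\eps$ is the profile of a map with $\nu\le1/2$. By Lemma
\ref{lem:spare},
\[
 w=1-q/\eps\in\cC[m,O(m)] .
\]
Let $y=(p+q)/(1+2\eps)$. As $p+q=1+2q$, we have
$1-y=2\eps w/(1+2\eps)$. The identity
$1=y^N(q/\eps+w)+(1-y)\sum_{j<N}y^j$ therefore takes the form
\begin{equation}\label{eq:final}
 1=\frac{q\,y^N}{\eps}+w\left[y^N+\frac{2\eps}{1+2\eps}
 \sum_{j=0}^{N-1}y^j(p-q)^{N-j}\right].
\end{equation}
The bracket is a homogeneous polynomial of degree $N$ in $p$ and $q$. As
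$\eps\to0$ its coefficients tend to those of $(p+q)^N$. For large $n$
they are all positive. Then (\ref{eq:final}) shows that
\[
 1\in\cC[m',O(\eta m')],\qquad m'=(N+1)m .
\]
Since $\eta$ is arbitrary, statement (b) of Theorem \ref{thm:main}
follows from Lemma \ref{lem:post}. \qed

\subsection{Rates and the integral representation}

\noindent{\bf Proof of Corollary \ref{cor:rate}:} By Theorem
\ref{thm:mono} the supremum is at most the infimum. If $m/n$ is at most
the infimum, apply Theorem \ref{thm:main} to $\bP^{\ot n}$ and
$\bP'^{\ot m}$. This gives conversions with ratio at least
$m/((1+\eta)n)$ for every $\eta>0$, and proves equality.

If the rate exceeds one, then $\bP^{\ot k}\succeq\bP'^{\ot l}$ for some
$l>k$. Converting in blocks and discarding spare copies gives
$\bP^{\ot n}\succeq\bP'^{\ot n}$ for all large $n$. For such an $n$, use
the catalyst of \cite{DFLY},
\[
 {\bf C}=\frac1n\bigoplus_{j=0}^{n-1}\bP^{\ot j}\ot\bP'^{\ot(n-1-j)}.
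\]
Up to reordering of factors, $\bP\ot{\bf C}$ and $\bP'\ot{\bf C}$ differ
in a single summand, which is $\bP^{\ot n}/n$ in the first and
$\bP'^{\ot n}/n$ in the second. Conversely, either relation implies
$H(\bP)\ge H(\bP')$ for all $H\in\cF$. \qed

\noindent{\bf Proof of Theorem \ref{thm:class}:} Lemma \ref{lem:spare}
uses only that the source is separated. Hence for each $\bP$ there is
$k$ with $\bE^{\ot k}\succeq\bP$, and $0\le H(\bP)\le kH(\bE)$ for every
additive relative entropy $H$. So non-zero members of $\cF$ can be
normalized, and $\Sigma$ is compact by Tychonoff's theorem. Monotonicity
and additivity are preserved by pointwise limits and by integration.
This proves the ``if'' part.

Each experiment defines a continuous function
$\widehat\bP(H')=H'(\bP)$ on $\Sigma$. The differences
$\widehat\bP-\widehat{\bP'}$ form an additive group containing
$\widehat\bE=1$. Let $H$ be an additive relative entropy. If
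$\widehat\bP\ge\widehat{\bP'}$, apply Theorem \ref{thm:main} to the
separated experiment $\bP\ot\bE$ and to $\bP'\ot\bE$. It gives
$H(\bP)\ge H(\bP')$. Therefore
\[
 \widehat\bP-\widehat{\bP'}\ \longmapsto\ H(\bP)-H(\bP')
\]
is a well-defined positive additive functional on the group. It extends
to the rational span, where it is bounded by $H(\bE)$ times the supremum
norm, and then to the closure of that span. A norm-preserving
Hahn--Banach extension to $C(\Sigma)$ attains its norm at $1$, and so is
positive. The Riesz representation theorem gives $\mu$. \qed

\subsection{Remaining questions}

We have worked, as in \cite{LR}, with invertible density matrices.
States with different supports are not covered. When the rate in
Corollary \ref{cor:rate} is exactly one, we do not decide whether
$\bP^{\ot n}\succeq\bP'^{\ot n}$ for some $n$. The proof also gives no
bound on the number of copies needed.

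Different colourings can define the same member of $\cF$, and it would
be useful to have a parametrization of $\Sigma$ without repetitions.
Finally, the Hessian of a smooth additive relative entropy of pairs is a
monotone Riemannian metric whenever it is positive definite. It is
natural to ask which operator monotone functions in the correspondence
of \cite{Pz,LR} arise in this way.

\end{document}
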